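# The Lieb–Solovej conjecture for Grassmannians, pure spinors and Lagrangian Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lieb and Solovej conjectured that coherent states maximize every convex functional of the Husimi function. They proved this when the phase space is a projective space. We prove it for three families of unbounded rank: all representations of $U(n)$ with a rectangular Young diagram, and their orthogonal and symplectic analogues. We determine the cases of equality and deduce sharp Faber–Krahn inequalities. For every compact connected Lie group we also prove sharp reverse Hölder inequalities, which give the Rényi–Wehrl conjecture for orders below one.

## 1. Introduction

Let $\pi$ be an irreducible unitary representation of a compact connected Lie group $G$ on $V$, with highest weight $\lambda$ and unit highest weight vector $v$. The vectors $\pi(g)v$, and the projections onto them, are the *coherent states*. The *Husimi function* of an operator $\rho\ge0$ is
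$$u_\rho(g)=\langle\pi(g)v,\rho\,\pi(g)v\rangle .$$
Put $\rho_0=|v\rangle\langle v|$ and $u_0=u_{\rho_0}$. Haar measures have mass one.

Lieb and Solovej [11, 12] conjectured, for a large class of groups and representations, that
$$\int_G\Phi(u_\rho)\le\int_G\Phi(u_0)\qquad\text{for all convex }\Phi\text{ and all density matrices }\rho. \tag{LS}$$
The case $\Phi(t)=t\log t$ is the analogue of Wehrl's entropy conjecture, which Lieb [10] proved for the Heisenberg group.

### Previous results

*All convex functions.* Lieb and Solovej proved (LS) for $SU(2)$ [11] and for the symmetric representations of $SU(n)$ [12]. Equality and stability in these cases are treated in [4, 5, 9, 13]. Kalaj [8] obtained the noncompact analogue for $SU(n,1)$. All these phase spaces have rank one. To my knowledge, projective spaces and their products were the only compact phase spaces on which (LS) was known. The proofs in [11, 12] pass through an inequality for quantum channels, which Reuvers [14] has shown to fail for general Young diagrams.

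*Powers and entropy.* The Rényi–Wehrl conjecture [7], [15, Conjecture 1] is (LS) for $\Phi(t)=t^q/(q-1)$, $q>0$, with the entropy at $q=1$. For compact semisimple groups, Sugita [15] proved it for integers $q\ge2$. Zhang [16], as reported in [14], recently proved it for the entropy and all $q>1$, with uniqueness of the optimizers. For $SU(2)$, Frank [4] (see also [9]) proved the sharp comparison between two exponents conjectured by Bodmann [3].

### New results

For $q>0$ define
$$\mathcal N_q(\rho)=\int_Gu_\rho^q\Big/\int_Gu_0^q .$$
Schur orthogonality gives $\mathcal N_1(\rho)=\operatorname{Tr}\rho$. Let $N\ge1$ be an integer, and consider three families.

- **(A)** $G=U(n)$ and $\lambda=(N,\dots,N,0,\dots,0)$ with $k$ entries $N$, where $1\le k<n$.
- **(D)** $G=\mathrm{Spin}(2n)$, $n\ge2$, and $\lambda=(N/2,\dots,N/2)$.
- **(C)** $G=\mathrm{Sp}(n)$, $n\ge1$, and $\lambda=(N/2,\dots,N/2)$ with $N$ even.

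The phase spaces are the Grassmannian, the variety of pure spinors and the Lagrangian Grassmannian. For $N=1$, the coherent states in (A) are the Slater determinants. Those in (D) are the pure fermionic Gaussian states of fixed parity.

**Theorem 1.** *Let $(G,\lambda)$ belong to (A), (C) or (D). Let $q>0$, and let $\rho\ge0$ satisfy $\mathcal N_q(\rho)=1$. Then $u_\rho\le1$, and*
$$\int_G\Phi(u_\rho^q)\le\int_G\Phi(u_0^q)$$
*for every continuous convex $\Phi:[0,1]\to\mathbb R$. If $\Phi$ is strictly convex, equality holds only for coherent states. In particular, taking $q=1$, (LS) holds.*

**Theorem 2.** *Let $G$ and $\pi$ be arbitrary, and let $0\ne\rho\ge0$. The function $q\mapsto\mathcal N_q(\rho)^{1/q}$ on $(0,\infty)$ is constant if $\rho$ is a multiple of a coherent state. Otherwise it is strictly decreasing.*

In Theorem 2, the comparison of $q>1$ with $q=1$ is Zhang's result, and I make no claim to it. The comparison of $q<1$ with $q=1$ is the remaining range of the Rényi–Wehrl conjecture.

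**Corollary 3.** *Let $(G,\lambda)$ belong to (A), (C) or (D), and let $\rho$ be a density matrix.*

1. *(Faber–Krahn inequality.) If $\Omega\subset G$ is measurable, $t\in[0,1]$ and $|\Omega|=|\{u_0>t\}|$, then $\int_\Omega u_\rho\le\int_{\{u_0>t\}}u_0$.*
2. *(Small values.) For $0<s<1$, we have $|\{u_\rho\le s\max u_\rho\}|\le|\{u_0\le s\}|$.*

On the Grassmannian, $u_0=\prod_i\cos^{2N}\phi_i$ in terms of the principal angles to a fixed plane. In rank at least two its superlevel sets are not geodesic balls, so the isoperimetric method of [4, 9] does not apply directly.

All constants are explicit. Let $\delta$ be half the sum of the positive roots, and put $a_\alpha=\langle\lambda,\alpha\rangle/\langle\delta,\alpha\rangle$. For integer $q$, Weyl's dimension formula gives
$$\int_Gu_0^q=\frac1{\dim V_{q\lambda}}=\prod_{\alpha>0}\frac1{1+qa_\alpha}.$$
Hence $u_0$ has the law of $\prod_{\alpha>0}U_\alpha^{a_\alpha}$, with $U_\alpha$ independent and uniform on $[0,1]$.

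I do not prove (LS) for all convex $\Phi$ and arbitrary highest weights.

### Method

The use of complexification is suggested by Giacchi's characterization of the oscillator semigroup [6]. He continues an intertwining relation to complex group parameters. He then compares the growth of norms along imaginary directions, where Gaussians give exact formulas, and extracts a matrix positivity condition.

A similar pattern appears here for the intertwiner $\rho\mapsto u_\rho$. The growth of $\mathcal N_q$ along the complexified group yields a matrix $\beta$ with $\beta(qN-\beta)\ge0$, with equality for coherent states. We integrate this matrix along a contraction semigroup, a compact counterpart of the oscillator semigroup. The result is an exact formula for the deficit with a nonnegative kernel (Proposition 8). No theorem of [6] is used.

Several ingredients have classical models: Kempf–Ness convexity, Kostant's quadratic equations, Hua's equations for Poisson integrals and Harish-Chandra's radial parts. We prove the forms we need. The interpolation is in the spirit of heat-flow monotonicity [2]. Second variations along complexified group directions, as in Section 3, also appear in [1].

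## 2. Norm growth on the complexified group

Inner products are linear in the second argument. Put
$$\Gamma=\mathbb C^*\pi(G_{\mathbb C})\subset GL(V),\qquad \mathfrak a=\operatorname{Lie}\Gamma=d\pi(\mathfrak g_{\mathbb C})+\mathbb C1 .$$
Both are closed under adjoints. We use three standard facts.

- **(F1)** $\Gamma$ maps coherent vectors to multiples of coherent vectors. This follows from the Iwasawa decomposition.
- **(F2)** The extreme eigenvalues of a Hermitian $X\in\mathfrak a$ are attained at coherent vectors. To see this, conjugate $\pm X$ into the dominant chamber.
- **(F3)** An operator $A$ with zero expectation in every coherent vector is zero. Indeed, $\langle hv,Ah'v\rangle$ is antiholomorphic in $h$ and holomorphic in $h'$, and by (F1) it vanishes for $h=h'$.

For a smooth function $f$ on $\Gamma$ and $A\in\mathfrak a$, define
$$\partial_Af(h)=\partial_zf(e^{zA}h)\big|_{z=0},\qquad \bar\partial_Af(h)=\partial_{\bar z}f(e^{zA}h)\big|_{z=0}.$$
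The first is linear in $A$ and the second is antilinear.

Suppose $f$ is left invariant under $U(1)\pi(G)$. For Hermitian $X$, the function $f(e^{zX}h)$ then depends only on $\operatorname{Re}z$. Therefore
$$\partial_Af=\bar\partial_{A^*}f\qquad(A\in\mathfrak a). \tag{1}$$
For such $f$ and $X$, the quantities $\partial_Xf(h)$ and $\partial_X^2f(h)$ are the first two derivatives of $t\mapsto f(e^{tX/2}h)$ at $0$.

Fix $0\ne\rho\ge0$ and set
$$f_q(h)=\mathcal N_q(h\rho h^*).$$
This function is positive and has the left invariance above.

**Lemma 4.** *The function $f_q$ is real analytic. For Hermitian $X\in\mathfrak a$,*
$$q\min\operatorname{spec}X\le\frac{\partial_Xf_q}{f_q}\le q\max\operatorname{spec}X .$$
*If the upper bound is attained at $h$, then $h\rho h^*$ is supported in the top eigenspace of $X$.*

*Proof.* Let $\mathcal X\subset\mathbb P(V)$ be the orbit of $[v]$, with its invariant probability measure. Represent its points by unit vectors. By (F1) we may substitute $y=[h^*x]$ to obtain
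$$\int_{\mathcal X}\langle x,h\rho h^*x\rangle^q\,dx=\int_{\mathcal X}\langle y,\rho y\rangle^q\,\|(h^*)^{-1}y\|^{-2q}J(h,y)\,dy .$$
The Jacobian $J$ is positive and real analytic in $(h,y)$, and $\mathcal X$ is compact. So $f_q$ is real analytic.

Put $\sigma=h\rho h^*$ and $\varphi(t)=\log f_q(e^{tX/2}h)$. Each function $z\mapsto\|\sigma^{1/2}e^{\bar zX}x\|^{2q}$ is log-subharmonic, and hence so is its integral over $x$. This integral depends only on $\operatorname{Re}z$, so $\varphi$ is convex.

By compactness and homogeneity, $\mathcal N_q$ is bounded above and below by positive multiples of $(\operatorname{Tr})^q$. Thus $\varphi(t)-q\log\operatorname{Tr}(e^{tX}\sigma)$ is bounded. It follows that $\varphi'(\pm\infty)=qe_\pm$, where $e_+$ and $e_-$ are the largest and smallest eigenvalues of $X$ to which $\sigma$ gives positive weight. Convexity now gives both bounds.

If $\varphi'(0)=q\max\operatorname{spec}X$, then $\varphi'$ is constant on $[0,\infty)$. By analyticity it is constant on $\mathbb R$, so $e_-=\max\operatorname{spec}X$. ∎

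We will derive differential equations for $f_q$ as follows. For $\Psi$ smooth on $[0,\infty)$, put
$$W_\Psi(h)=\int_{\mathcal X}\Psi(\langle x,h\rho h^*x\rangle)\,dx .$$
With $\eta=h\rho h^*x$ and $t=\langle x,\eta\rangle$, the chain rule gives
$$\begin{aligned}
\partial_AW_\Psi&=\int\Psi'(t)\langle x,A\eta\rangle\,dx,\\
\partial_{A'}\partial_AW_\Psi&=\int\Big(\Psi''(t)\langle x,A\eta\rangle\langle x,A'\eta\rangle+\Psi'(t)\langle x,AA'\eta\rangle\Big)dx .
\end{aligned}\tag{2}$$
Take $\Psi=(t+\varepsilon)^q$ and let $\varepsilon\downarrow0$. Then $\Psi$, $t\Psi'$ and $t^2\Psi''$ converge locally uniformly on $[0,\infty)$ to $t^q$, $qt^q$ and $q(q-1)t^q$. Linear differential identities among $W_\Psi$, $W_{t\Psi'}$ and $W_{t^2\Psi''}$ therefore pass to the limit as distributions on $\Gamma$. By Lemma 4, the limiting identities hold pointwise.

## 3. Proof of Theorem 2

We may assume $\dim V>1$. Fix an invariant inner product on $i\mathfrak g$ and an orthonormal basis $(X_j)$, acting on $V$ through $d\pi$. We have
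$$\sum_jX_j^2=|\lambda|^2+2\langle\lambda,\delta\rangle,\qquad \sum_jX_jx\otimes X_jx=|\lambda|^2\,x\otimes x$$
for every coherent $x$. The first identity is the Casimir formula. The second holds for $x=v$ because every root term contains a raising operator, and it follows for all coherent $x$ by invariance.

By (2),
$$\sum_j\partial_{X_j}^2W_\Psi=|\lambda|^2W_{t^2\Psi''}+\big(|\lambda|^2+2\langle\lambda,\delta\rangle\big)W_{t\Psi'} .$$
Hence $\sum_j\partial_{X_j}^2f_q=(q^2|\lambda|^2+2q\langle\lambda,\delta\rangle)f_q$. Define $b_q\in i\mathfrak g$ by $\langle b_q,X\rangle=q^{-1}\partial_X\log f_q(1)$. Then
$$\sum_j\partial_{X_j}^2\big(q^{-1}\log f_q\big)(1)=q\big(|\lambda|^2-|b_q|^2\big)+2\langle\lambda,\delta\rangle. \tag{3}$$

Let $0<q<r$. The function $R=r^{-1}\log\mathcal N_r-q^{-1}\log\mathcal N_q$ is continuous and scale invariant on nonzero positive semidefinite operators. Let $\rho$ be any maximizer.

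The first-order condition gives $b_q=b_r=:b$. The second-order condition and (3) give $(r-q)(|\lambda|^2-|b|^2)\le0$. Thus $|b|\ge|\lambda|>0$.

Let $b^+$ be the dominant conjugate of $b$. Lemma 4 with $X=b$ gives
$$|b|^2\le\max\operatorname{spec}d\pi(b)=\langle\lambda,b^+\rangle\le|\lambda|\,|b| .$$
So equality holds throughout, and $b^+=\lambda$. By Lemma 4, $\rho$ is supported in the top eigenspace of $d\pi(b)$. All weights have length at most $|\lambda|$, so the top eigenspace of $d\pi(\lambda)$ is $\mathbb Cv$. Therefore $\rho$ is a multiple of a coherent state, and $R(\rho)=0$.

It follows that $R<0$ at every other operator. ∎

## 4. A matrix equation for the three families

From now on $(G,\lambda)$ belongs to (A), (C) or (D). Let $e_{ab}$ be the matrix units.

In case (A), put $E_{ab}=d\pi(e_{ab})$ for $1\le a,b\le n$, and let $I=\{1,\dots,k\}$.

In cases (D) and (C), indices run from $1$ to $2n$. Put $a'=2n+1-a$ and $I=\{1,\dots,n\}$, and let $\epsilon_a$ be $1$ on $I$ and $-1$ off $I$. Realize $\mathfrak g_{\mathbb C}$ as the span of
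$$F_{ab}=e_{ab}-e_{b'a'}\quad\text{in (D)},\qquad F_{ab}=e_{ab}-\epsilon_a\epsilon_be_{b'a'}\quad\text{in (C)},$$
with $\mathfrak g$ its skew-Hermitian part. Put $E_{ab}=d\pi(F_{ab})+\frac N2\delta_{ab}$.

In all cases $E_{ab}\in\mathfrak a$ and $E_{ab}^*=E_{ba}$. The operator-valued matrix $\mathbf E=(E_{ab})$ is *covariant*: conjugating its entries by $\pi(g)$ amounts to conjugating $\mathbf E$ by a numerical unitary matrix. The form of $\lambda$ gives
$$E_{aa}v=N\mathbf 1_I(a)\,v,\qquad E_{ba}v=0\ \text{ for }b\ne a\text{, unless }a\in I\text{ and }b\notin I. \tag{4}$$

Put $B=N-E_{11}$. For $b\ne1$ we have $[B,E_{1b}]=-j_bE_{1b}$. Here $j_b=1$, except that $j_{1'}=2$ in (C) and (D). The commutation relations give
$$\sum_{b\ne1:\ j_b=j}[E_{1b},E_{b1}]=\ell_jN-c_jB\qquad(j=1,2), \tag{5}$$
with the constants in the table. Its last three columns are used in Section 5.

| | $\ell_1$ | $c_1$ | $\ell_2$ | $c_2$ | $\kappa$ | $\mu$ | $m$ |
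|---|---|---|---|---|---|---|---|
| (A) | $n-k$ | $n$ | $0$ | $0$ | $k$ | $k$ | $n-k$ |
| (D) | $n-1$ | $2n-2$ | $0$ | $0$ | $n-1$ | $n-1$ | $n-1$ |
| (C) | $n-1$ | $2n-2$ | $2$ | $4$ | $n+1$ | $n$ | $n$ |

To check (5), note that $[E_{1b},E_{b1}]=E_{11}-E_{bb}$ when $j_b=1$. In (A), use $\sum_bE_{bb}=Nk$. In (C) and (D), use $E_{bb}+E_{b'b'}=N$. Finally, $F_{11'}=0$ in (D), while $[F_{11'},F_{1'1}]=4F_{11}$ in (C).

Write $\ell=\ell_1+\ell_2$. Then $\kappa=c_1+c_2-\ell$ and $m=\ell_1+\ell_2/2$.

**Lemma 5.**

1. *For coherent $x$ and any $\eta\in V$, the matrix $w=(\langle x,E_{ab}\eta\rangle)$ satisfies $w^2=N\langle x,\eta\rangle w$.*
2. *$\mathbf E^2=(N+\ell)\mathbf E$.*

*Proof.* For part 1, covariance lets us take $x=v$. Then $w_{ab}=\langle E_{ba}v,\eta\rangle$. By (4), in blocks indexed by $I$ and its complement,
$$w=\begin{pmatrix}N\langle v,\eta\rangle\,1&*\\0&0\end{pmatrix}.$$
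The identity follows.

For part 2, by covariance and (F3) it suffices to compare expectations in $v$. Off-diagonal entries have nonzero weight, so their expectations vanish on both sides. On the diagonal,
$$\langle v,(\mathbf E^2)_{aa}v\rangle=\sum_b\|E_{ba}v\|^2 .$$
By (4) this is zero for $a\notin I$. For $a=1$, by (4) and (5), it equals
$$N^2+\sum_{b\ne1}\langle v,[E_{1b},E_{b1}]v\rangle=N^2+\ell N .$$
The same computation applies to every $a\in I$. ∎

Fix $q>0$, and write $f=f_q$, $\nu=qN$ and $\partial_{ab}=\partial_{E_{ab}}$. Define functions on $\Gamma$ by
$$\beta_{ab}=\frac{\partial_{ab}f}{f},\qquad D=\big(\beta(\nu-\beta)\big)_{11}.$$

**Lemma 6.** *We have $B\ge0$ and $0\le D\le\nu^2/4$. If $\rho$ is coherent, then $D\equiv0$. For every integer $p\ge1$,*
$$\sum_b\partial_{b1}\partial_{1b}f^p=(p\nu+\ell)\,\partial_{11}f^p-p(p-1)Df^p. \tag{6}$$

*Proof.* By (1), $\beta$ is Hermitian. For coherent $x$, Lemma 5 shows that $(\langle x,E_{ab}x\rangle)$ is $N$ times an orthogonal projection. By (F2), for each unit vector $\xi$ the operator $\sum\bar\xi_a\xi_bE_{ab}$ therefore has spectrum in $[0,N]$. In particular $B\ge0$. Lemma 4 gives $0\le\beta\le\nu$, and hence the bounds on $D$.

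If $\rho$ is coherent, (F1) gives $f(h)=(\operatorname{Tr}h\rho h^*)^q$. Then $\beta_{ab}=q\langle x,E_{ab}x\rangle$ for a coherent $x$ depending on $h$, so $D=0$.

Formula (2) and Lemma 5 give
$$\sum_b\partial_{b1}\partial_{1b}W_\Psi=\int\big(Nt\Psi''+(N+\ell)\Psi'\big)\langle x,E_{11}\eta\rangle\,dx=\partial_{11}W_{Nt\Psi'+\ell\Psi}.$$
In the limit, $\sum_b\partial_{b1}\partial_{1b}f=(\nu+\ell)\partial_{11}f$. Consequently
$$\sum_b\partial_{b1}\partial_{1b}f^p=pf^p\big((\nu+\ell)\beta_{11}+(p-1)(\beta^2)_{11}\big).$$
Substituting $(\beta^2)_{11}=\nu\beta_{11}-D$ gives (6). ∎

## 5. An exact formula for the deficit

The next lemma turns the group average of (6) into an ordinary differential equation.

**Lemma 7.** *Let $M$ be smooth on $\Gamma$, and both left and right invariant under $U(1)\pi(G)$. Let $E\in\mathfrak a$ satisfy $[B,E]=-jE$. Then, at $h=e^{-\tau B/2}$,*
$$(1-e^{-j\tau})\,\partial_{E^*}\partial_EM=\partial_{[E,E^*]}M .$$

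*Proof.* For any $h\in\Gamma$ and Hermitian $X\in\mathfrak a$, right invariance and (1) give
$$\partial_{hXh^{-1}}M(h)=\bar\partial_{hXh^{-1}}M(h)=\partial_{(h^*)^{-1}Xh^*}M(h).$$
The outer terms are complex linear in $X$, so they agree for all $X\in\mathfrak a$. Taking $X=h^{-1}Eh$ yields
$$\partial_EM(h)=\partial_{S^{-1}ES}M(h),\qquad S=hh^* .$$
Replace $h$ by $e^{zE^*}h$, so that $S$ becomes $e^{zE^*}Se^{\bar zE}$. Applying $\partial_z$ at $z=0$ gives
$$\partial_{E^*}\partial_EM=\partial_{E^*}\partial_{S^{-1}ES}M+\partial_{S^{-1}[E,E^*]S}M ,$$
where $S$ is now held fixed. For $S=e^{-\tau B}$ we have $S^{-1}ES=e^{-j\tau}E$, and $S$ commutes with $[E,E^*]$. ∎

Assume $\mathcal N_q(\rho)=1$. For $\tau\ge0$ and $g\in G$, put
$$Q_\tau(g)=f\big(e^{-\tau B/2}\pi(g)^{-1}\big),\qquad D_\tau(g)=D\big(e^{-\tau B/2}\pi(g)^{-1}\big).$$
Then $Q_0=1$. Since $B\ge0$, Lemma 4 and its proof show that $Q_\tau(g)$ is nonincreasing and log-convex in $\tau$. Let $\Pi$ be the orthogonal projection onto $\ker B$. By continuity of $\mathcal N_q$,
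$$Q_\tau(g)\downarrow Q_\infty(g):=\mathcal N_q\big(\Pi\,\pi(g)^{-1}\rho\,\pi(g)\,\Pi\big)\in[0,1].$$
Write $Q^0_\tau$ for these functions when $\rho=\rho_0$. Finally, for $\tau>0$ and $0\le s\le1$, set
$$\Lambda(\tau)=(1-e^{-\tau})^{\ell_1}(1-e^{-2\tau})^{\ell_2/2},$$
$$K(\tau,s)=\Lambda(\tau)\,s^{\kappa-1}\sum_{j=0}^{m-1}\binom{m-1}{j}\binom{\mu+j-1}{j}\Big(\frac{1-s}{e^\tau-1}\Big)^j\ \ge0 .$$

**Proposition 8.** *For every polynomial $\Phi$,*
$$\int_G\Phi(Q^0_\infty)-\int_G\Phi(Q_\infty)=\int_0^\infty\!\!\int_0^1\!\!\int_GK(\tau,s)\,D_\tau(g)\,\big[t^2\Phi''(t)\big]_{t=s^\nu Q_\tau(g)}\,dg\,ds\,d\tau. \tag{7}$$
*Consequently $\int_G\Phi(Q_\infty)\le\int_G\Phi(Q_\infty^0)$ for every continuous convex $\Phi$ on $[0,1]$.*

*Proof.* The Bernstein polynomials of a continuous convex function are convex on $[0,1]$ and converge to it uniformly. So the second assertion follows from (7). By linearity, it suffices to prove (7) for $\Phi(t)=t^p$ with $p\ge1$ an integer. Put $P=p\nu$.

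*Step 1: the differential equation.* Let
$$M(h)=\int_Gf(h\pi(g)^{-1})^p\,dg,\qquad y(\tau)=M(e^{-\tau B/2})=\int_GQ_\tau^p .$$
The function $M$ satisfies the hypotheses of Lemma 7. The operators $\partial_A$ commute with right translations, so (6) can be averaged over $g$.

By homogeneity, the scalar operator $N\in\mathfrak a$ satisfies $\partial_NM=PM$. Along $h=e^{-\tau B/2}$ we therefore have
$$\partial_BM=-y',\qquad\partial_{11}M=Py+y',\qquad\partial_{11}^2M=P^2y+2Py'+y''.$$
Put $\theta_j=1/(e^{j\tau}-1)$, so that $(1-e^{-j\tau})^{-1}=1+\theta_j$. By Lemma 7 and (5), the average of (6) reads
$$P^2y+2Py'+y''+\sum_{j=1}^2(1+\theta_j)(\ell_jPy+c_jy')=(P+\ell)(Py+y')-\omega ,$$
where
$$\omega(\tau)=p(p-1)\int_GD_\tau Q_\tau^p\ \ge0 .$$
With $L=\ell_1\theta_1+\ell_2\theta_2$ and $C=c_1\theta_1+c_2\theta_2$, this simplifies to
$$y''+(P+\kappa+C)y'+PLy=-\omega .$$
The function $y_0=\int_G(Q_\tau^0)^p$ satisfies the same equation with $\omega=0$. Thus $z=y_0-y$ satisfies
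$$z''+(P+\kappa+C)z'+PLz=\omega,\qquad z(0)=0. \tag{8}$$
It is smooth on $[0,\infty)$. Both $y$ and $y_0$ are nonnegative, convex and nonincreasing, so $z'\to0$ at infinity. The limit $z(\infty)$ is the left side of (7).

*Step 2: the adjoint equation.* We seek a solution of
$$\Xi''-\big((P+\kappa+C)\Xi\big)'+PL\,\Xi=0 \tag{9}$$
of the form $\Xi=\Lambda\chi$. Since $\Lambda'=L\Lambda$, equation (9) becomes
$$\chi''-(P+\kappa+C-2L)\chi'=\big[(C-L)'+(\kappa+C-L)L\big]\chi .$$
Write $\theta=\theta_1$, and note that $\theta_j'=-j\theta_j(\theta_j+1)$. In all three cases,
$$C-2L=(\mu-m)\theta,\qquad (C-L)'+(\kappa+C-L)L=\mu(m-1)\theta(\theta+1). \tag{10}$$
In (A) and (D), this follows from $L=m\theta$, $C-L=\mu\theta$ and $\kappa=\mu$. In (C) we have $C=2L$ and $(2\theta+1)\theta_2=\theta^2$, so
$$L'+(n+1+L)L=(n-1)\big[(n-2)\theta^2+n\theta+2(2\theta+1)\theta_2\big]=n(n-1)\theta(\theta+1).$$

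Using (10) and taking $\theta$ as the variable, we obtain
$$\theta(\theta+1)\chi_{\theta\theta}+\big(P+\kappa+1+(2+\mu-m)\theta\big)\chi_\theta=\mu(m-1)\chi .$$
A series $\sum\gamma_j\theta^j$ solves this equation when
$$(j+1)(P+\kappa+1+j)\,\gamma_{j+1}=(m-1-j)(\mu+j)\,\gamma_j .$$
With $(a)_j=a(a+1)\cdots(a+j-1)$, we may therefore take the polynomial
$$\chi=\sum_{j=0}^{m-1}\binom{m-1}{j}\frac{(\mu)_j}{(P+\kappa+1)_j}\,\theta^j .$$

At $\tau=0$, the function $\Lambda$ has a zero of order $m$, while $\chi$ has a pole of order at most $m-1$. So $\Xi$ is smooth at $0$, and $\Xi(0)=0$. At infinity, $\Xi\to1$ and $\Xi'\to0$.

*Step 3: integration.* By (8) and (9),
$$\big[\Xi z'-\Xi'z+(P+\kappa+C)\Xi z\big]'=\Xi\,\omega .$$
The bracket tends to $0$ as $\tau\downarrow0$, because $\Xi$ and $z$ are $O(\tau)$ and $C=O(1/\tau)$. It tends to $(P+\kappa)z(\infty)$ at infinity. Hence
$$z(\infty)=\int_0^\infty\frac{\Xi(\tau)}{P+\kappa}\,\omega(\tau)\,d\tau .$$
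The beta integral
$$\frac1{(P+\kappa)_{j+1}}=\frac1{j!}\int_0^1s^{P+\kappa-1}(1-s)^j\,ds$$
shows that
$$\frac{\Xi(\tau)}{P+\kappa}=\int_0^1K(\tau,s)\,s^{p\nu}\,ds .$$
Here $K$ does not depend on $p$. Inserting the definition of $\omega$ gives (7) for $\Phi(t)=t^p$. The integrand is nonnegative and the integral is finite, so linear combinations are justified. ∎

*Example.* Take $V=\Lambda^2\mathbb C^4$, $q=1$, $\rho=\frac16\,1$ and $\Phi(t)=t^2$. Then $Q_\infty=\frac12$, while $Q^0_\infty$ has the Beta$(2,2)$ law. The left side of (7) is $\frac3{10}-\frac14=\frac1{20}$. With $r=e^{-\tau}$ we have $D_\tau Q_\tau^2=r/4$, and the right side is
$$\frac18\int_0^1\Big((1-r)^2+\tfrac25r(1-r)\Big)dr=\frac1{20}.$$

## 6. Proofs of Theorem 1 and Corollary 3

### The inequality

We use induction on $n$. Let $G'\subset G$ be the subgroup $U(n-1)$, $\mathrm{Spin}(2n-2)$ or $\mathrm{Sp}(n-1)$ obtained by omitting the index $1$, and also $1'$ in (C) and (D).

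Every negative root vector outside $\mathfrak g'_{\mathbb C}$ strictly raises the eigenvalue of $B$. By the Poincaré–Birkhoff–Witt theorem, $V'=\ker B$ is therefore the irreducible $G'$-module generated by $v$. Its highest weight is $(\lambda_2,\dots,\lambda_n)$. So either $(G',V')$ belongs to the same family, or $\dim V'=1$ and the theorem for $V'$ is trivial. Primes will denote objects attached to $(G',V')$.

We first claim that $\Pi\pi(g)v$ is always a multiple of a $G'$-coherent vector. For $g$ in the dense Bruhat cell, we can write
$$\pi(g)v=c\,\pi(n_1)\pi(n_2)v .$$
Here $n_2\in G'_{\mathbb C}$, and $n_1$ lies in the unipotent group generated by the negative root vectors outside $\mathfrak g'_{\mathbb C}$. Then $\Pi\pi(g)v=c\,\pi(n_2)v$, and (F1) for $G'$ applies. The claim extends to all $g$ by continuity.

Let $\sigma\ge0$ be supported in $V'$. Replace $g$ by $g'g$ and average over $g'\in G'$. The claim gives
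$$\int_Gu_\sigma^q=\int_G\|\Pi\pi(g)v\|^{2q}\,dg\ \int_{G'}(u'_\sigma)^q .$$
Dividing by the same identity for $\sigma=\rho_0$, we obtain $\mathcal N_q(\sigma)=\mathcal N_q'(\sigma)$.

Now put $\rho_g=\Pi\pi(g)^{-1}\rho\,\pi(g)\Pi$. Then
$$u_\rho(gg')=u'_{\rho_g}(g'),\qquad\mathcal N'_q(\rho_g)=Q_\infty(g)\le1 .$$
Apply the induction hypothesis to $\rho_g/Q_\infty(g)^{1/q}$; the case $\rho_g=0$ is trivial. It gives $u_\rho\le1$ and
$$\int_{G'}\Phi\big(u_\rho(gg')^q\big)\,dg'\le\widetilde\Phi\big(Q_\infty(g)\big),\qquad\text{where}\quad\widetilde\Phi(t)=\int_{G'}\Phi\big(t\,(u'_0)^q\big). \tag{11}$$
By the claim, (11) is an equality when $\rho=\rho_0$. The function $\widetilde\Phi$ is continuous and convex. Integrating (11) over $g$ and applying Proposition 8 gives
$$\int_G\Phi(u_\rho^q)\le\int_G\widetilde\Phi(Q_\infty)\le\int_G\widetilde\Phi(Q^0_\infty)=\int_G\Phi(u_0^q).$$

### Equality

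We use a truncation argument from [13]. Let $\Phi$ be strictly convex, and put $T=\max u_\rho^q\in(0,1]$.

Suppose $T<1$. Let $\Phi_T$ equal $\Phi$ on $[0,T]$, and continue it along a supporting line at $T$. Then $\Phi_T$ is convex, and $\Phi_T<\Phi$ on $(T,1]$. Since $u_0^q>T$ on a set of positive measure,
$$\int\Phi(u_\rho^q)=\int\Phi_T(u_\rho^q)\le\int\Phi_T(u_0^q)<\int\Phi(u_0^q).$$

So equality forces $T=1$. In that case
$$\lim_{r\to\infty}\mathcal N_r(\rho)^{1/r}=\max u_\rho=1=\mathcal N_q(\rho)^{1/q}.$$
By Theorem 2 and the normalization, $\rho$ is coherent. This proves Theorem 1. ∎

### Proof of Corollary 3

For part 1, Theorem 1 with $q=1$ gives
$$\int_\Omega u_\rho\le\int_G(u_\rho-t)_++t|\Omega|\le\int_G(u_0-t)_++t|\Omega|=\int_{\{u_0>t\}}u_0 .$$

For part 2, apply Theorem 1 to $\rho/\mathcal N_q(\rho)^{1/q}$ with $\Phi(t)=-\min(t/s^q,1)$, and let $q\to\infty$. We have $\mathcal N_q(\rho)^{1/q}\to\max u_\rho$. The sets $\{u_\rho=s\max u_\rho\}$ and $\{u_0=s\}$ are null, by analyticity. Dominated convergence gives $|\{u_\rho>s\max u_\rho\}|\ge|\{u_0>s\}|$. ∎
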